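# Polynomial Diffeomorphisms of $\mathbf C^2$: Equilibrium States and the Pressure Gap

Claude

*Autonomous unpublished manuscript*

## §1. Introduction

A polynomial map of $\mathbf C$ of degree $d>1$ has exactly one invariant measure of entropy $\log d$ ([Ly], [Ma]). This measure belongs to a large family. Given a Hölder function $\varphi$, one may look for the invariant measures which maximize $h(\nu)+\int\varphi\,d\nu$. These are the *equilibrium states* of $\varphi$, and the maximum is its *pressure*. There is exactly one equilibrium state when the pressure exceeds the average of $\varphi$ over every invariant measure ([Pr], [DU]). This gap occurs precisely when all equilibrium states have positive Lyapunov exponent [IR]. For the potentials $-t\log|f'|$ see [MS] and [PR], and for endomorphisms of $\mathbf P^k$ see [UZ] and [BD1].

Now let $f$ be a polynomial diffeomorphism of $\mathbf C^2$ of dynamical degree $d>1$. Its Jacobian is constant, and after replacing $f$ by $f^{-1}$ if necessary we assume throughout that $|\mathrm{Jac}\,f|\le1$. Every invariant probability measure lives on the compact set $K$ of bounded orbits. Bedford, Lyubich and Smillie [BLS1] proved that $f$ has a unique measure of maximal entropy $\mu$, and that its support $J^*\subset K$ is the closure of the saddle points.

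Much has since been learned about $\mu$. It mixes exponentially and satisfies the central limit theorem ([Di], [BD2]), and saddle points equidistribute to it exponentially fast [dTDK]. The uniqueness theorem has been carried to higher dimensions (see [dT], [LZ]). Existence and uniqueness of the equilibrium states of other weights is Problem 4 in §9 of the list [He], where a bound on $\max\varphi-\min\varphi$ is allowed.

For smooth diffeomorphisms of real surfaces, Buzzi, Crovisier and Sarig have developed a general theory ([BCS1], [BCS2], [BCS3]), and Luo and Yang [LuY] have applied it to potentials whose oscillation is less than the topological entropy. Its central property, *strong positive recurrence*, has strong consequences in every dimension, but it has to be verified. Burguet, Liao and Tong [BLT] verify it, for the zero potential, when the entropy exceeds the second largest growth rate of the exterior powers of the derivative. That criterion never applies to $f$: the unstable direction has real dimension two, so this rate is at least the positive exponent of $\mu$, which is at least $\log d$ by [BS3].

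In this paper we establish strong positive recurrence for every $f$ and a large family of potentials. Let $L$ be either $K$ or $J^*$. For an invariant probability measure $\nu$ on $L$, let $\chi(\nu)$ be the average of the positive part of the larger Lyapunov exponent. For a Hölder function $\varphi$ on $L$ and $t\in\mathbf R$, put
$$P_\nu(\varphi,t)=h(\nu)+\int\varphi\,d\nu-t\chi(\nu),\qquad P(\varphi,t)=\sup_\nu P_\nu(\varphi,t),\qquad b(\varphi)=\max_\nu\int\varphi\,d\nu .$$
An equilibrium state is a measure which attains $P(\varphi,t)$. In §5 we prove: *If $P(\varphi,t)>b(\varphi)$, there is exactly one equilibrium state. It has support $J^*$, it is Bernoulli and exponentially mixing, and the pressure is real analytic along lines through $(\varphi,t)$ near that point* (Theorem 5.1).

The uniqueness is quantitative. For $\varphi=0$ and $t=0$ it strengthens the theorem of [BLS1] as follows: *For every invariant probability measure $\nu$ and every $\alpha$-Hölder function $\xi$,*
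$$\Big|\int\xi\,d\nu-\int\xi\,d\mu\Big|\le C\|\xi\|_\alpha\sqrt{\log d-h(\nu)},\qquad|\chi(\nu)-\chi(\mu)|\le C\sqrt{\log d-h(\nu)} .$$

One would like to drop the hypothesis altogether. This is impossible: in §6 we give a Lipschitz potential with two equilibrium states on $J^*$. For $t=0$ the hypothesis is in fact the exact one: *$P(\varphi,0)>b(\varphi)$ holds if and only if every ergodic equilibrium state is of saddle type, and if and only if there is a unique equilibrium state and its entropy is positive* (Theorem 6.1). It holds whenever $\max\varphi-\min\varphi<\log d$, and on $K$ this bound is sharp. This answers the problem from [He].

For $\varphi=0$ we obtain a statement with no hypothesis on $f$: *The function $t\mapsto P(0,t)$ is real analytic, with a unique equilibrium state, on the whole half-line to the left of its first zero $t_0$* (Theorem 6.4). In general analyticity fails at $t_0$. For real maps of entropy $\log d$ more is true: *Every Hölder potential has a unique equilibrium state, and $P(0,t)$ is analytic past $t_0$* (Theorem 7.1).

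The main new step is a description of limits of saddle measures (Theorem 4.1). We parametrize unstable manifolds by $\mathbf C$, normalized by the Green function as in Bedford and Smillie [BS8], and split a limit measure according to the order of vanishing $j$ of the limiting parametrizations. The part of order $j$ contributes the fraction $1/j$ of its exponent, and only the part of order one contributes entropy. The principle that a loss of exponent forces a loss of entropy is due to [BCS2] and Burguet [Bu] for real surfaces, where it rests on Yomdin's reparametrizations [Yo]. Here their place is taken by an elementary estimate for subharmonic functions. The passage from strong positive recurrence to uniqueness, mixing and analyticity is quoted from [BCS3].

The methods of §§3–4 are mainly those of complex analysis, while §2 and §5 use smooth ergodic theory. §2 collects the results we quote and shows how to apply them to $f$. §3 constructs a compact space of unstable parametrizations, and §4 proves the entropy estimate. The main theorem is proved in §5, and its range is examined in §6. Real maps are treated in §7, and §8 records what remains open.

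## §2. Preliminaries from Ergodic Theory

**2.1. Green functions, exponents and entropy**

Let $K^\pm$ be the sets of points with bounded forward, respectively backward, orbit. The Green functions $G^\pm\ge0$ are continuous and plurisubharmonic, vanish exactly on $K^\pm$, and are pluriharmonic elsewhere. They satisfy $G^\pm\circ f=d^{\pm1}G^\pm$, and $\max(G^+,G^-)$ is proper (see [FM], [BS1]).

The Lyapunov exponents $\chi_1(x)\ge\chi_2(x)$ have sum $\log|\mathrm{Jac}\,f|\le0$. We put $\chi(\nu)=\int\max(\chi_1,0)\,d\nu$. We extend the entropy $h$ homogeneously to finite invariant measures. Then $h$ and $\chi$ are additive, and both are the integrals of their values on the ergodic components. The Margulis–Ruelle inequality reads
$$h(\nu)\le2\chi(\nu).\tag{2.1}$$
A *saddle measure* is an ergodic probability measure with $\chi(\nu)>0$. It has invariant complex line fields $E^u$ and $E^s$. By (2.1), every other ergodic measure has entropy zero.

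**2.2. Saddle measures**

We use the following results from [BLS1] (Proposition 2.6, Corollaries 9.3 and 9.4, Theorem 9.6).

- Almost every unstable manifold $W^u(x)$ of a saddle measure is conformally equivalent to $\mathbf C$.
- $J^*$ is the closure of the saddle points, and it contains the support of every saddle measure.
- For any saddle points $p,p'$, the manifolds $W^s(p)$ and $W^u(p')$ have a transverse intersection.

By [BLS2], there are saddle points of every sufficiently large period.

The conditional measures of a saddle measure $\nu$ on unstable manifolds have pointwise dimension $h(\nu)/\chi(\nu)$ (Ledrappier and Young [LY], applied to the extension of $f$ in §2.4). Hence, if $\nu(E)>0$, then
$$\dim_H\big(E\cap W^u(x)\big)\ge h(\nu)/\chi(\nu)\quad\text{for almost every }x\in E.\tag{2.2}$$

**2.3. Homoclinic classes and strong positive recurrence**

Let $F$ be a smooth diffeomorphism of a closed Riemannian manifold $M$. Two hyperbolic ergodic measures are *related* if unstable manifolds of each meet stable manifolds of the other transversally, for sets of points of positive measure. This is an equivalence relation, and by Katok [Kat] each such measure is related to a periodic orbit $O$.

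The *homoclinic class* $HC(O)$ is the closure of the union of the periodic orbits related to $O$. It is transitive and contains the support of every measure related to $O$. Its *period* is the greatest common divisor of the periods of these orbits. There is an invariant Borel set $X(O)$, the *Borel homoclinic class*, whose ergodic measures are exactly those related to $O$. See [BCS1] and [BCS3] for these facts.

We consider potentials
$$\Phi=\varphi-t\log\|DF|_{E^u}\|,\tag{2.3}$$
where $\varphi$ is Hölder on $M$ and $t\in\mathbf R$. As in [BCS1], $\Phi$ is set equal to $-\infty$ at points where there is no unstable space $E^u$. We assume that $DF|_{E^u}$ is conformal on $X(O)$, so that $\log\|DF|_{E^u}\|$ is a multiple of the geometric potential of [BCS3]. Let $P_X(\Phi)$ be the supremum of $h(\nu)+\int\Phi\,d\nu$ over the invariant probability measures on $X=X(O)$.

**Theorem A** ([BCS1], §1.6). *Suppose the class of $O$ has period one. Among the ergodic measures which maximize $h(\nu)+\int\Phi\,d\nu$ on $M$, at most one is hyperbolic and related to $O$. If it exists, it is Bernoulli and its support is $HC(O)$.*

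A set $\Lambda$ is an *$(a,\epsilon)$-Pesin block* with constant $N$ if there are splittings $E^s\oplus E^u$ along the orbits of its points such that
$$\max\big(\|DF^{l}|_{E^s(F^ny)}\|,\ \|DF^{-l}|_{E^u(F^ny)}\|\big)\le Ne^{-al+\epsilon|n|}\tag{2.4}$$
for all $y\in\Lambda$, $n\in\mathbf Z$ and $l\ge0$. One says that $F$ is *strongly positively recurrent* for $\Phi$ on $X$ if there is $a>0$ with the following property. For each $\epsilon>0$ there are a Borel $(a,\epsilon)$-Pesin block $\Lambda$ and $\tau>0$ such that $\nu(\Lambda)>\tau$ for every ergodic $\nu$ on $X$ with $h(\nu)+\int\Phi\,d\nu>P_X(\Phi)-\tau$.

**Theorem B** ([BCS3], Theorem G). *Suppose that $X$ has period one and that $F$ is strongly positively recurrent for $\Phi$ on $X$. Then exactly one measure on $X$ attains $P_X(\Phi)$. It is Bernoulli, and Hölder observables have exponential decay of correlations and satisfy the almost sure invariance principle. For every $\Psi$ of the form (2.3), the function $s\mapsto P_X(\Phi+s\Psi)$ is real analytic near $0$.*

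**2.4. Passage to a closed manifold**

To apply these theorems we must extend $f$ without enlarging the homoclinic class of its saddles. We do this by adding one dimension.

**Lemma 2.1.** *There is a smooth diffeomorphism $F$ of $M=S^4\times S^1$ which has the form $(x,s)\mapsto(f(x),s/2)$ near $K\times\{0\}$, and a neighborhood $U$ of $K\times\{0\}$, such that:*

(i) *every ergodic measure of $F$ is either carried by $K\times\{0\}$ or gives $U$ measure zero;*

(ii) *for any saddle orbit $O$ of $f$, the measures related to $O$ are exactly the saddle measures of $f$. The class of $O$ is $J^*\times\{0\}$ and has period one.*

*Proof.* By [Pa] there is a diffeomorphism $g$ of $S^4=\mathbf C^2\cup\{\infty\}$ which equals $f$ on a ball containing $V=\{G^+\le d,\ G^-\le1\}$. Let $\rho:S^4\to[0,1]$ be smooth, equal to $0$ near $K$ and equal to $1$ on $V\cap\{G^+\ge1\}$.

Write $S^1=\mathbf R/10\mathbf Z$, $I=[-1,4]$ and $A=[2,4]$. Choose increasing diffeomorphisms $k_0,k_1$ of $\mathbf R$, commuting with translation by $10$, such that $k_0(s)=s/2$ on $[-1,1]$, $k_0(A)\subset A$ and $k_1(I)\subset A$. Each $k_r=(1-r)k_0+rk_1$, $0\le r\le1$, is a diffeomorphism which maps $I$ into $I$ and $A$ into $A$. Put
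$$F(x,s)=\big(g(x),k_{\rho(x)}(s)\big),\qquad U=\{G^+<1,\ G^-<1\}\times(-1,1).$$
Give $M$ a metric which is Euclidean near $K\times\{0\}$.

We claim that a forward recurrent point $(x,s)\in U$ lies in $K\times\{0\}$. If $G^+(x)>0$, the orbit of $x$ stays in $V$ until it reaches $V\cap\{G^+\ge1\}$. At the next step the second coordinate enters $A$, and it stays there, which contradicts recurrence. So $G^+(x)=0$. Then $G^-(f^nx)\to0$, and recurrence gives $x\in K$. The second coordinate is now halved at each step, so $s=0$. This proves the claim, and (i) follows by Poincaré recurrence.

A homoclinic class of $F$ contains a recurrent point with dense orbit. So if it meets $U$, it lies in $K\times\{0\}$. In particular, a measure related to $O$ is a saddle measure of $f$. Conversely, a saddle measure of $f$ is hyperbolic for $F$, so it is related to a periodic orbit $O'$. The class of $O'$ meets $U$, so $O'$ is a saddle orbit of $f$. By §2.2 all saddle orbits of $f$ are related, since the heteroclinic orbits joining them lie in $K$. The remaining assertions of (ii) also follow from §2.2. ∎

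**Proposition 2.2.** *For every $(\varphi,t)$, at most one equilibrium state is a saddle measure. Such a state is Bernoulli, has support $J^*$, and has positive entropy.*

*Proof.* Extend $\varphi$ to a Hölder function on $M$ which is very negative outside $U$. By Lemma 2.1(i), a saddle measure which attains $P(\varphi,t)$ then maximizes $h+\int\Phi$ on $M$. So Theorem A applies. A Bernoulli measure which is not a point mass has positive entropy. ∎

## §3. Normalized Unstable Manifolds

In this section we lift all saddle measures to one compact space, on which the exponent is the integral of a continuous function. The normalization, and the use of orders of vanishing, are taken from [BS8].

Write $D(w,r)$ for an open disk in $\mathbf C$, and $\Delta=D(0,1)$. Let $Q=K^-\cap\{G^+\le1\}$, a compact set. Fix $c>0$ such that $G^+<1/d$ at all points within distance $c$ of $K$. Fix $R\ge2$ such that $\mathrm{diam}\,Q\le Rc$ and $f$ is $R$-Lipschitz on a ball containing these points.

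Let $\nu$ be a saddle measure. For $x$ in an invariant set $\mathcal R\subset K$ of full measure there is a conformal parametrization $\psi_x:\mathbf C\to W^u(x)\subset K^-$ with $\psi_x(0)=x$. The subharmonic function $G^+\circ\psi_x$ vanishes at $0$. It does not vanish identically, since $K$ is bounded. Hence
$$M_x(r)=\max_{|\zeta|\le r}G^+(\psi_x(\zeta))$$
is continuous, convex in $\log r$, unbounded, and strictly increasing where it is positive. We normalize $\psi_x$ by requiring that $M_x(1)=1$ and that the first nonzero coordinate of $\psi_x'(0)$ be positive. Then $\psi_x$ depends measurably on $x$, and $\psi_x(\Delta)\subset Q$.

Two parametrizations of the same unstable manifold differ by an affine map. So there are numbers $\lambda_x$ with
$$f(\psi_x(\zeta))=\psi_{fx}(\lambda_x\zeta),\qquad\text{and therefore}\qquad M_x(1/|\lambda_x|)=1/d.\tag{3.1}$$
Put $\kappa(x)=\|\psi_x'(0)\|$. By the Schwarz lemma, $\kappa\le Rc$.

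A *small disk* is a map $\omega:\Delta\to\mathbf C^2$ of the form $\omega(\zeta)=\psi_x(w+r\zeta)$, with $x\in\mathcal R$ and $r\ne0$, whose image has diameter at most $c$. Its *core* is $\omega(D(0,1/2))$.

**Lemma 3.1.** (i) *$1<|\lambda_x|\le R$ for $x\in\mathcal R$.*

(ii) *If $z=\omega(\zeta_0)\in\mathcal R$ lies in the core of a small disk, then $\omega(\zeta)=\psi_z(s(\zeta-\zeta_0))$ with $|s|\le2$. In particular $\|\omega'(\zeta_0)\|\le2\kappa(z)$.*

*Proof.* By (3.1), $|\lambda_x|>1$, and $\|\psi_x(\zeta)-x\|>c$ for some $\zeta$ with $|\zeta|=1/|\lambda_x|$. The Schwarz lemma gives $\|\psi_x(\zeta)-x\|\le Rc|\zeta|$, which proves (i). In (ii), $\psi_z$ maps $D(0,|s|/2)$ into $\omega(\Delta)$, where $G^+<1/d$. Since $M_z(1)=1$, we have $|s|/2\le1$. ∎

Let $Y$ be the set of sequences $(\psi_n,\lambda_n)_{n\in\mathbf Z}$, where $\psi_n:\Delta\to Q$ is holomorphic, $\psi_n(0)\in K$ and $1\le|\lambda_n|\le R$, such that
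$$f(\psi_n(\zeta/\lambda_n))=\psi_{n+1}(\zeta)\quad\text{for }\zeta\in\Delta,\tag{3.2}$$
$$\max_{|\zeta|\le1/|\lambda_n|}G^+(\psi_n(\zeta))=1/d\quad\text{whenever }|\lambda_n|>1.\tag{3.3}$$
These conditions are closed under locally uniform convergence, so $Y$ is compact and metrizable by Montel's theorem. The shift $\sigma$ is a homeomorphism of $Y$. The functions $\pi=\psi_0(0)$ and $\kappa=\|\psi_0'(0)\|$ are continuous, and $\pi\circ\sigma=f\circ\pi$.

For $1\le j<\infty$, let $Y_j$ be the set where $\psi_0-\psi_0(0)$ vanishes to order exactly $j$ at $0$. Let $Y_\infty$ be the set where $\psi_0$ is constant. By (3.2) these Borel sets are invariant. The map $x\mapsto(\psi_{f^nx}|_\Delta,\lambda_{f^nx})_n$ lifts each saddle measure $\nu$ to an ergodic measure $\hat\nu$ on $Y_1$.

**Lemma 3.2.** *On $Y_\infty$ we have $|\lambda_0|=1$. If $\eta$ is a finite invariant measure on $Y_j$ with $j<\infty$, then*
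$$\chi(\pi_*\eta)=j\int\log|\lambda_0|\,d\eta .$$

*Proof.* The first assertion follows from (3.3). For the second we may assume that $\eta$ is an ergodic probability measure. Let $v_n\ne0$ be the coefficient of $\zeta^j$ in $\psi_n$. By (3.2),
$$Df^n(v_0)=(\lambda_0\cdots\lambda_{n-1})^jv_n .$$
By recurrence, $\log\|v_n\|$ is bounded along a subsequence for almost every point. The theorems of Birkhoff and Oseledec now show that $j\int\log|\lambda_0|\,d\eta$ is a Lyapunov exponent of $\pi_*\eta$. It is nonnegative and the two exponents have nonpositive sum, so it is the larger one. ∎

Let $q_*\ge0$ be the largest number such that $|\lambda_x|\ge e^{q_*}$ almost everywhere for every saddle measure. The condition $q_*>0$ is the quasi-expansion of [BS8], imposed on all saddle measures rather than on periodic ones. We put $q=q_*$ if $L=J^*$, and $q=0$ otherwise. The lifts of all saddle measures are carried by the compact invariant set
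$$Y^q=\{|\lambda_n|\ge e^q\text{ for all }n\}.$$

**Lemma 3.3.** *Every invariant probability measure $\nu$ on $L$ satisfies $\chi(\nu)\ge q$.*

*Proof.* We may assume $q>0$, so that $L=J^*$. The compact set $\pi(Y^q)$ contains the saddle points, hence $J^*$. So $\nu=\pi_*\eta$ for some invariant measure $\eta$ on $Y^q$. By Lemma 3.2, $Y^q$ is disjoint from $Y_\infty$, and $\chi(\nu)\ge\int\log|\lambda_0|\,d\eta\ge q$. ∎

## §4. Entropy of Limit Measures

This section is devoted to the following theorem. Since $Y$ is compact, it applies to a subsequence of any sequence of saddle measures.

**Theorem 4.1.** *Let $\nu_k$ be saddle measures whose lifts converge to a measure $\eta$ on $Y$. Put $\nu^j=\pi_*(\eta|_{Y_j})$ for $1\le j\le\infty$, so that $\nu_k\to\sum_j\nu^j$. Then*
$$\lim_{k\to\infty}\chi(\nu_k)=\int\log|\lambda_0|\,d\eta=\sum_{j<\infty}\frac{\chi(\nu^j)}{j},\qquad\limsup_{k\to\infty}h(\nu_k)\le h(\nu^1).$$

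The first formula follows at once from Lemma 3.2. For the second we follow small disks under $f^m$. We will see that a disk has only $O(m^2)$ descendants if we prescribe either the position of the orbit or the fact that $\kappa$ is small. Both cases come from one lemma.

**Lemma 4.2.** *There is an absolute constant $C_0$ with the following property. Let $g:D(0,3/4)\to\mathbf C^2$ be holomorphic with $\|g\|\le1$, and let $0<\epsilon\le1/4$. Then there are at most $C_0\log^2(1/\epsilon)$ disks $D(w,\rho)$, with $|w|\le1/2$ and $\rho\le1/16$, on which $\|g\|\le4\epsilon$, and such that the disks $D(w,\rho/2)$ cover*
$$Z=\{\zeta:|\zeta|\le1/2,\ \|g(\zeta)\|\le\epsilon\}.$$

*Proof.* The function $v=\log^+(\|g\|/2\epsilon)$ is subharmonic, and $0\le v\le\log(1/\epsilon)$. Let $\mathfrak m$ be its Riesz measure. Jensen's formula between the radii $5/8$ and $3/4$ gives
$$\mathfrak m(D(0,5/8))\le6\log(1/\epsilon).\tag{4.1}$$
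For $w\in Z$, let $r(w)$ be the largest $r\le1/16$ such that $\|g\|\le4\epsilon$ on $D(w,r)$. Since $\|g'\|\le8$ on $D(0,5/8)$, we have $r(w)\ge\epsilon/4$.

Suppose that $r=r(w)<1/16$. Then $v=\log2$ at some point of $\partial D(w,r)$. By the Poisson inequality, the mean of $v$ over $\partial D(w,2r)$ is at least $\frac13\log2$. On the other hand $\|g-g(w)\|\le5\epsilon$ on $D(w,r)$, so the Schwarz lemma gives $v=0$ on $D(w,r/5)$. Jensen's formula between the radii $r/5$ and $2r$ yields
$$\mathfrak m(D(w,2r))\ge\frac{\log2}{3\log10}>\frac1{10}.\tag{4.2}$$

For $\rho=2^{-i}/16$, $i\ge0$, let $Z_\rho=\{w\in Z:\rho\le r(w)<2\rho\}$. Only $O(\log(1/\epsilon))$ of these sets are nonempty. In each one choose a maximal set of points $w$ at mutual distances at least $\rho/2$. The disks $D(w,\rho/2)$ cover $Z_\rho$, and $\|g\|\le4\epsilon$ on $D(w,\rho)$.

For $\rho=1/16$ the number of chosen points is bounded by an absolute constant. For smaller $\rho$, the disks $D(w,2r(w))$ lie in $D(0,5/8)$ and have radius less than $4\rho$, so no point belongs to more than $17^2$ of them. By (4.1) and (4.2), their number is $O(\log(1/\epsilon))$. ∎

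Fix $m\ge1$ and put $\epsilon=R^{-m}/8$. Let $\mathcal P$ be a finite Borel partition of $K$ into sets of diameter at most $c\epsilon$, and let $0<\delta\le c\epsilon$. Let $\mathcal A$ be the partition of $Y$ whose elements are
$$\{\kappa\le\delta\}\qquad\text{and}\qquad\{\kappa>\delta\}\cap\pi^{-1}B,\quad B\in\mathcal P .$$
Thus $\mathcal A$ records the position of a point only when $\kappa$ is not small.

**Lemma 4.3.** *There is a constant $C_1$, depending only on $f$, such that every saddle measure $\nu$ satisfies*
$$m\,h(\nu)\le h_{\hat\nu}(\sigma^m,\mathcal A)+\log(C_1m^2).$$

*Proof.* We identify points of $\mathcal R$ with their lifts. Choose $C_1$ so that $N=C_1m^2\ge C_0\log^2(1/\epsilon)$ for all $m$.

*Claim.* Let $\omega$ be a small disk and let $A\in\mathcal A$. There are at most $N$ small disks of the form $\zeta\mapsto f^m(\omega(w+\rho\zeta))$ whose cores contain $f^mz$ for every $z\in\mathcal R\cap A$ in the core of $\omega$.

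First let $A=\{\kappa\le\delta\}$, and put $g=\omega'/4c$. By the Cauchy estimate, $\|g\|\le1$ on $D(0,3/4)$. By Lemma 3.1(ii), the parameters of the points $z$ belong to the set $Z$ of Lemma 4.2. On each disk $D(w,\rho)$ given by that lemma we have $\|\omega'\|\le16c\epsilon$, so its image under $\omega$ has diameter at most $2c\epsilon$.

Next let $A\subset\pi^{-1}B$. We may assume that there is a point $y\in B\cap\omega(\Delta)$, and we put $g=(\omega-y)/c$. Again $\|g\|\le1$, and the parameters of the points $z$ belong to $Z$. Each $\omega(D(w,\rho))$ now has diameter at most $8c\epsilon$.

In both cases the diameters are at most $cR^{-m}$. Discard the images which miss $K$. By induction on $i\le m$, the $i$-th iterate of a remaining one meets $K$ and has diameter at most $cR^{i-m}$. By (3.1), the $m$-th iterate is a small disk. This proves the Claim.

Write $H=h_{\hat\nu}(\sigma^m,\mathcal A)$, $\chi=\chi(\nu)$ and $\lambda_z^{(n)}=\lambda_z\lambda_{fz}\cdots\lambda_{f^{n-1}z}$. Let $0<\theta<\chi$. The Shannon–McMillan–Breiman limit for $(\sigma^m,\mathcal A)$ has integral $H$, so it is at most $H$ on a set of positive measure. Also $\frac1n\log|\lambda_z^{(n)}|\to\chi$ almost everywhere, by Lemma 3.2. By Egorov's theorem there is a set $E\subset\mathcal R$ with $\nu(E)>0$ such that, for all large $n$:

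- $E$ meets at most $e^{n(H+\theta)}$ elements of $\bigvee_{i<n}\sigma^{-im}\mathcal A$;
- $|\lambda_z^{(nm)}|\ge e^{nm(\chi-\theta)}$ for all $z\in E$.

Fix a small disk $\omega$, and apply the Claim $n$ times along each of these itineraries. We obtain at most $N^ne^{n(H+\theta)}$ disks $D(w,\rho)$ such that each $f^{nm}(\omega(w+\rho\zeta))$ is a small disk, and such that the disks $D(w,\rho/2)$ cover $\omega^{-1}(E)\cap D(0,1/2)$.

Consider one for which $D(w,\rho/2)$ contains a point $\zeta_0$ of this set, and put $z=\omega(\zeta_0)$. Apply Lemma 3.1(ii) at $f^{nm}z$ and pull back by (3.1). This gives
$$\omega(w+\rho\zeta)=\psi_z\big(s(\zeta-\zeta_1)/\lambda_z^{(nm)}\big),\qquad|s|\le2,$$
where $w+\rho\zeta_1=\zeta_0$. Differentiating at $\zeta_1$, we get
$$\rho\,\|\omega'(\zeta_0)\|\le2Rc\,e^{-nm(\chi-\theta)}.$$
Since $\omega$ is an immersion, $\|\omega'\|$ is bounded below on $D(0,1/2)$. So the part of $E$ in the core of $\omega$ has Hausdorff dimension at most
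$$\frac{H+\theta+\log N}{m(\chi-\theta)}.$$
Each unstable manifold is covered by countably many cores. By (2.2), this number is therefore at least $h(\nu)/\chi$. Now let $\theta\to0$. ∎

*Proof of Theorem 4.1.* Fix $m$. Choose $\delta$ so that $\eta\{\kappa=\delta\}=0$, and take $\mathcal P$ from a cubical grid whose faces have $\pi_*\eta$-measure zero. The elements of $\mathcal A$ then have $\eta$-null boundaries, so
$$\limsup_{k\to\infty}h_{\hat\nu_k}(\sigma^m,\mathcal A)\le h_\eta(\sigma^m,\mathcal A).$$

The right side is additive in the invariant measure. Outside $Y_1$ we have $\kappa=0$, so $\mathcal A$ is trivial there and contributes nothing. On $Y_1$, the partition $\mathcal A$ is coarser than the join of $\pi^{-1}\mathcal P$ with a partition into two sets. Hence
$$h_\eta(\sigma^m,\mathcal A)\le m\,h(\nu^1)+\log2 .$$
By Lemma 4.3,
$$\limsup_{k\to\infty}h(\nu_k)\le h(\nu^1)+\frac{\log(2C_1m^2)}m .$$
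Letting $m\to\infty$ completes the proof. ∎

## §5. The Unique Equilibrium State

We now prove the main theorem. Write $t^+=\max(t,0)$. Since $q\ge0$, the hypothesis below holds whenever $P(\varphi,t)>b(\varphi)$.

**Theorem 5.1.** *Let $\varphi$ be Hölder on $L$, let $t\in\mathbf R$, and suppose that*
$$\gamma:=P(\varphi,t)-b(\varphi)+qt^+>0.\tag{5.1}$$

(i) *There is exactly one equilibrium state $\mu_{\varphi,t}$. It is a saddle measure of positive entropy with support $J^*$.*

(ii) *The measure $\mu_{\varphi,t}$ is Bernoulli. Hölder observables have exponential decay of correlations and satisfy the almost sure invariance principle.*

(iii) *For every Hölder function $\xi$ and every $t'\in\mathbf R$, the function $s\mapsto P(\varphi+s\xi,t+st')$ is real analytic near $0$.*

(iv) *For $0<\alpha\le1$ there is a constant $C$ such that, for every invariant probability measure $\nu$ on $L$ and every $\xi$ with $\|\xi\|_\alpha\le1$,*
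$$\Big|\int\xi\,d\nu-\int\xi\,d\mu_{\varphi,t}\Big|+|\chi(\nu)-\chi(\mu_{\varphi,t})|\le C\sqrt{P(\varphi,t)-P_\nu(\varphi,t)} .$$

We abbreviate $P=P(\varphi,t)$, $P_\nu=P_\nu(\varphi,t)$ and $b=b(\varphi)$, and we put $a=\gamma/(4+2|t|)$.

**Lemma 5.2.** *If $\nu$ is ergodic and $P_\nu\ge P-\gamma/2$, then $\chi(\nu)\ge a$.*

*Every sequence of ergodic measures $\nu_k$ with $P_{\nu_k}\to P$ has a subsequence which converges to an equilibrium state $\nu$ and along which $\chi(\nu_k)\to\chi(\nu)$. Moreover $\chi_1\ge a$ at $\nu$-almost every point.*

*Proof.* For $t\ge0$, Lemma 3.3 gives $h(\nu)\ge P_\nu-b+tq\ge\gamma/2$. For $t<0$ we have $h(\nu)+|t|\chi(\nu)\ge P_\nu-b\ge\gamma/2$. In both cases (2.1) gives $\chi(\nu)\ge a$.

So the $\nu_k$ are eventually saddle measures. Pass to a subsequence whose lifts converge to a measure $\eta$, necessarily carried by $Y^q$. Put $\nu=\pi_*\eta$ and $\beta=\eta(Y_1)$.

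Suppose that $t\ge0$. By Theorem 4.1 and Lemma 3.2,
$$P\le P_{\nu^1}+\int_{Y\setminus Y_1}\big(\varphi\circ\pi-t\log|\lambda_0|\big)\,d\eta\le\beta P+(1-\beta)(b-tq)=P-(1-\beta)\gamma .$$
Hence $\beta=1$. Thus $\nu=\nu^1$ is an equilibrium state, and $\chi(\nu_k)\to\chi(\nu)$.

Suppose that $t<0$. Theorem 4.1 gives $\limsup h(\nu_k)\le h(\nu)$ and $\lim\chi(\nu_k)\le\chi(\nu)$. Therefore
$$P\le P_\nu-|t|\big(\chi(\nu)-\lim\chi(\nu_k)\big)\le P,$$
and the same conclusions follow.

Almost every ergodic component of $\nu$ is an equilibrium state, so the last assertion follows from the first. ∎

Convergence of the exponents produces uniform Pesin blocks. This implication is due to Buzzi, Crovisier and Sarig [BCS3]. We include a proof, which is short in our setting. Let $\Lambda_N(\epsilon)$ be the Borel set of Oseledec regular points of $K$ with $\chi_1>0$ which satisfy (2.4) for $f$, with $a/4$ in place of $a$. These sets increase with $N$.

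**Lemma 5.3.** *Let $\nu_k$ be saddle measures with $\nu_k\to\nu$ and $\chi(\nu_k)\to\chi(\nu)$. Suppose that $\chi_1\ge a$ at $\nu$-almost every point. Then for each $\epsilon>0$ there is $N$ such that $\nu_k(\Lambda_N(\epsilon))\ge1/2$ for all large $k$.*

*Proof.* Let $B$ be a bound for $\log\|Df^{\pm1}\|$ on $K$. Choose $\theta>0$ with $32\theta(B+a)\le\min(\epsilon,a/4)$. Put
$$u_p=\tfrac1p\log\|Df^p|_{E^u}\|\ \le\ \bar u_p=\tfrac1p\log\|Df^p\| .$$
The functions $\bar u_p$ are continuous and converge boundedly to $\chi_1$ at $\nu$-almost every point. So for large $p$,
$$\nu\{\bar u_p\le3a/4\}<\theta,\qquad\int\bar u_p\,d\nu<\chi(\nu)+a\theta/4 .$$
The set on the left is closed, and $\int u_p\,d\nu_k=\chi(\nu_k)\to\chi(\nu)$. Hence for large $k$,
$$\nu_k\{\bar u_p\le3a/4\}<\theta,\qquad\int(\bar u_p-u_p)\,d\nu_k<a\theta/4 .$$
By Markov's inequality, $\nu_k\{u_p\le a/2\}<2\theta$.

The same argument applies to $f^{-1}$, whose larger exponent is $\chi_1-\log|\mathrm{Jac}\,f|\ge\chi_1$. Fix a $p$ which serves for both. Let $S$ be the set where $\|Df^p|_{E^s}\|$ or $\|Df^{-p}|_{E^u}\|$ exceeds $e^{-pa/2}$. By invariance, $\nu_k(S)<4\theta$ for large $k$.

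The maximal ergodic theorem, applied to $f$ and $f^{-1}$, gives a set of points $y$ of $\nu_k$-measure at least $1/2$ such that
$$\#\{i:|i|<n,\ f^iy\in S\}\le32\theta n\qquad\text{for all }n\ge1 .$$
Since $E^s$ is a complex line, $\log\|Df^l|_{E^s}\|$ is a Birkhoff sum. It differs by at most $2pB$ from the Birkhoff sum of length $l$ of $\frac1p\log\|Df^p|_{E^s}\|$. Thus, for these $y$,
$$\log\|Df^l|_{E^s(f^ny)}\|\le2pB-\tfrac a2l+32\theta(B+a)(|n|+l)\le2pB-\tfrac a4l+\epsilon|n| .$$
The same estimate holds for $Df^{-l}$ on $E^u$. So we may take $N=e^{2pB}$. ∎

*Proof of Theorem 5.1.* Let $F$ be as in Lemma 2.1, let $X$ be the Borel homoclinic class of a saddle orbit, and let $\Phi$ be given by (2.3). The ergodic measures on $X$ are the saddle measures of $f$, so $P_X(\Phi)=P$ by Lemma 5.2.

Add the direction of $S^1$ to $E^s$. Then each nonempty $\Lambda_N(\epsilon)\times\{0\}$, with $N\ge1$, is a $(\min(a/4,\log2),\epsilon)$-Pesin block for $F$. Suppose that $F$ is not strongly positively recurrent for $\Phi$ on $X$. Then there are $\epsilon>0$ and saddle measures $\nu_k$ with
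$$P_{\nu_k}>P-1/k,\qquad\nu_k(\Lambda_k(\epsilon))\le1/k .$$
This contradicts Lemmas 5.2 and 5.3. So Theorem B applies.

By Lemma 5.2, almost every ergodic component of an equilibrium state on $L$ is a saddle measure. Hence every equilibrium state is carried by $X$. Now (i) and (ii) follow from Theorem B and Proposition 2.2.

The functions $P$ and $b$ are Lipschitz in $t$ and in the uniform norm of $\varphi$, so (5.1) is an open condition. Thus $P$ agrees with $P_X$ at all nearby pairs, and (iii) follows from Theorem B.

We deduce (iv) from (iii). Inequalities of this form go back to Kadyrov [Kad]; see also [RS] and [BCS3]. Put $p(s)=P(\varphi+s\xi,t)$ and $D(\nu)=P-P_\nu$. For every $\nu$ we have
$$p(s)\ge P_\nu+s\int\xi\,d\nu .$$
Taking $\nu=\mu_{\varphi,t}$ shows that $p'(0)=\int\xi\,d\mu_{\varphi,t}$. By Taylor's formula there are $s_0>0$ and $C'$, depending on $\xi$, such that
$$s\Big(\int\xi\,d\nu-\int\xi\,d\mu_{\varphi,t}\Big)\le D(\nu)+C's^2\qquad\text{for }|s|\le s_0 .$$
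Let $D_0>0$ be an upper bound for $D$, and take $s=\pm s_0\sqrt{D(\nu)/D_0}$. For $\nu\ne\mu_{\varphi,t}$ we obtain
$$\Big|\int\xi\,d\nu-\int\xi\,d\mu_{\varphi,t}\Big|\le C_\xi\sqrt{D(\nu)} .$$
By the uniform boundedness principle, applied to the functionals $(\nu-\mu_{\varphi,t})/\sqrt{D(\nu)}$ on $C^\alpha(L)$, we may take $C_\xi\le C\|\xi\|_\alpha$. The estimate for $\chi$ is obtained in the same way from $s\mapsto P(\varphi,t+s)$. ∎

*Remark.* Take $L=K$, $\varphi=0$ and $t=0$. Then $\gamma=\log d$, and (iv) gives the two inequalities of §1.

## §6. The Range of Uniqueness

We first take $t=0$ and show that the hypothesis of Theorem 5.1 is then necessary as well as sufficient. The result is the analogue in $\mathbf C^2$ of the theorem of [IR].

**Theorem 6.1.** *For a Hölder function $\varphi$ on $L$ the following are equivalent:*

(1) *$P(\varphi,0)>b(\varphi)$;*

(2) *there is exactly one equilibrium state, and it has positive entropy;*

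(3) *every ergodic equilibrium state is a saddle measure.*

*These conditions hold if $\max\varphi-\min\varphi<\log d$. They hold for every $\varphi$ if all ergodic measures on $L$ are saddle measures.*

*Proof.* By Theorem 5.1, (1) implies (2). By (2.1), (2) implies (3).

If (1) fails, then $P(\varphi,0)=b(\varphi)$. An ergodic measure which attains $b(\varphi)$ is then an equilibrium state of entropy zero. By Proposition 2.2 it is not a saddle measure, so (3) fails.

Finally, $P(\varphi,0)\ge P_\mu(\varphi,0)\ge\log d+\min\varphi$, while $b(\varphi)\le\max\varphi$. This gives the first sufficient condition, and the second follows from (3). ∎

*Example 6.2.* Let $L=K$, and suppose that $f$ has an attracting cycle. Choose a Lipschitz function with $0\le\varphi\le\log d$ which vanishes on $J^*$ and equals $\log d$ on the cycle. Saddle measures live on $J^*$ and all other ergodic measures have entropy zero, so $P(\varphi,0)=\log d$. Both $\mu$ and the measure on the cycle are equilibrium states. Thus the bound $\log d$ in Theorem 6.1 is sharp.

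*Example 6.3.* Uniqueness can also fail on $L=J^*$. For $0<|a|<1$ let
$$f(x,y)=\big((1+a)x+(x^2-1)^2-ay,\ x\big).$$
At the two fixed points $z_\pm=\pm(1,1)$ the derivative is the same matrix, with eigenvalues $1$ and $a$. The vector $v=(1,1)$ and the form $\ell(x,y)=x-ay$ are invariant under it, so $\ell(D^2f^n(v,v))=8n$ at $z_\pm$. By the Cauchy estimates, $z_\pm\in\partial K^+$. Since $f$ is dissipative, $K^-=\partial K^-$ [FM]. Dujardin [Du, Theorem 1.1] proved that for dissipative $f$ every invariant measure on $\partial K^+\cap\partial K^-$ is supported in $J^*$. Hence $z_\pm\in J^*$.

Choose a norm in which $\|Df(z_\pm)\|=1$, and let $r(z)$ be the distance from $z$ to $\{z_+,z_-\}$. Then $\log^+\|Df\|\le Cr$ on $K$ for some $C>0$, so $h(\nu)\le2C\int r\,d\nu$ by (2.1). For $\varphi=-3Cr$ we get
$$P_\nu(\varphi,0)\le-C\int r\,d\nu .$$
The ergodic equilibrium states are therefore the two point masses at $z_\pm$.

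We now take $\varphi=0$ and write $P(t)=P(0,t)$. Put
$$t_0=\sup\{h(\nu)/\chi(\nu):\nu\text{ a saddle measure}\}\in(0,2].$$
This is the supremum of the unstable dimensions of saddle measures. The function $P$ is continuous, and it is positive exactly for $t<t_0$. So $t_0$ is its first zero.

**Theorem 6.4.** (i) *For every $f$, the function $P$ is real analytic on $(-\infty,t_0)$, and the conclusions of Theorem 5.1 hold for every $t<t_0$.*

(ii) *If $\inf\chi(\nu)=0$, the infimum being over invariant probability measures on $L$, then $P=0$ on $[t_0,\infty)$. In this case $P$ is not analytic at $t_0$.*

(iii) *If $\chi$ is bounded away from zero on saddle measures, then exactly one saddle measure has unstable dimension $t_0$.*

(iv) *If $q>0$, the assertions of (i) hold on an open interval containing $(-\infty,t_0]$.*

*Proof.* Here $b(0)=0$, so (5.1) reads $P(t)>-qt^+$. This gives (i) and (iv). In (ii), for $t\ge t_0$ we have $0\ge P(t)\ge-t\inf\chi=0$.

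For (iii), take saddle measures with $h(\nu_k)/\chi(\nu_k)\to t_0$ whose lifts converge. By Theorem 4.1,
$$h(\nu^1)\ge t_0\lim\chi(\nu_k)\ge t_0\chi(\nu^1),$$
and the middle term is positive. Every ergodic measure satisfies $h\le t_0\chi$. So equality holds for almost every ergodic component of $\nu^1$, and some of these components have positive entropy. This proves existence. A saddle measure of dimension $t_0$ is an equilibrium state for $(0,t_0)$, so uniqueness follows from Proposition 2.2. ∎

Case (ii) occurs in Example 6.3. So the interval in (i) cannot be enlarged in general, even for $L=J^*$.

## §7. Applications to Real Hénon Mappings

Suppose that $f$ has real coefficients and that its restriction to $\mathbf R^2$ has entropy $\log d$. By [BLS1, Theorem 10.1], $K=J^*\subset\mathbf R^2$. These maps include the horseshoes, and also maps with tangencies. For strongly dissipative maps at the first tangency, equilibrium states of the geometric potentials were studied by Senti and Takahasi [ST].

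**Theorem 7.1.** *Let $f$ be a real map of entropy $\log d$. Then the conclusions of Theorem 5.1 hold for $(\varphi,0)$ for every Hölder function $\varphi$. They also hold for $(0,t)$ for all $t$ in an open interval containing $(-\infty,t_0]$. Exactly one saddle measure has maximal unstable dimension.*

*Proof.* By Lemma 3.3 and Theorems 6.1 and 6.4, it is enough to show that $q>0$. For periodic points this is the quasi-expansion proved in [BS8, Theorem 4.6]. We check it for an arbitrary saddle measure.

Let $x\in\mathcal R$. Complex conjugation commutes with $f$ and fixes $x$, so it preserves $W^u(x)$. In the coordinate $\psi_x$ it is the reflection in a line through $0$, which after a rotation is the real axis. The zeros of $u=G^+\circ\psi_x$ correspond to points of $K\subset\mathbf R^2$, so they lie on this line. Thus $u$ is positive and harmonic in the upper and lower half-planes.

By the Poisson representation, the integral of a positive harmonic function over the upper half of $D(0,3)$ is at most an absolute constant times its value at $i$. Since $u(\pm i)\le1$, the submean inequality gives
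$$M_x(2)\le\frac1\pi\int_{D(0,3)}u\le C$$
with an absolute constant $C$. Now $M_x$ is convex in $\log r$, $M_x(1)=1$, and $M_x(1/|\lambda_x|)=1/d$. Hence
$$\frac{1-1/d}{\log|\lambda_x|}\le\frac C{\log2},$$
and so $q\ge(\log2)/(2C)$. ∎

## §8. Appendix: Concluding Remarks

The results above depend on the quoted theorems in different ways. Theorem 4.1 uses only the Green function, Pesin theory and the dimension formula (2.2). Proposition 2.2 is a direct combination of [BLS1] and [BCS1], once Lemma 2.1 is available, and it says nothing about existence. Lemma 5.2 supplies existence, together with the convergence of exponents that gives strong positive recurrence. The mixing, analyticity and stability statements then rest on Theorem B.

Theorem 6.1 determines exactly which Hölder potentials have a unique equilibrium state of positive entropy. For the geometric potentials two questions are left open. First, we do not determine the behavior of $P(t)$ for $t>t_0$ when all exponents on $L$ are bounded away from zero, except on the interval where $P(t)>-qt$. Second, we do not prove that $P$ is strictly convex on $(-\infty,t_0)$. By analyticity, it is strictly convex there unless it is affine, in which case $\mu$ itself has maximal unstable dimension.

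## References

[BLS1] E. Bedford, M. Lyubich & J. Smillie, *Polynomial diffeomorphisms of $\mathbf C^2$. IV: The measure of maximal entropy and laminar currents*, Invent. Math. **112** (1993), 77–125.

[BLS2] E. Bedford, M. Lyubich & J. Smillie, *Distribution of periodic points of polynomial diffeomorphisms of $\mathbf C^2$*, Invent. Math. **114** (1993), 277–288.

[BS1] E. Bedford & J. Smillie, *Polynomial diffeomorphisms of $\mathbf C^2$: currents, equilibrium measure and hyperbolicity*, Invent. Math. **103** (1991), 69–99.

[BS3] E. Bedford & J. Smillie, *Polynomial diffeomorphisms of $\mathbf C^2$. III*, Math. Ann. **294** (1992), 395–420.

[BS8] E. Bedford & J. Smillie, *Polynomial diffeomorphisms of $\mathbf C^2$. VIII: Quasi-expansion*, Amer. J. Math. **124** (2002), 221–271.

[BD1] F. Bianchi & T.-C. Dinh, *Equilibrium states of endomorphisms of $\mathbf P^k$ I: Existence and properties*, J. Math. Pures Appl. **172** (2023).

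[BD2] F. Bianchi & T.-C. Dinh, *Every complex Hénon map is exponentially mixing of all orders and satisfies the CLT*, Forum Math. Sigma **12** (2024).

[Bu] D. Burguet, *Maximal measure and entropic continuity of Lyapunov exponents for $C^r$ surface diffeomorphisms with large entropy*, Ann. Henri Poincaré **25** (2024).

[BLT] D. Burguet, G. Liao & Y. Tong, *Entropic continuity of Lyapunov exponents in arbitrary dimension*, arXiv:2611.34165.

[BCS1] J. Buzzi, S. Crovisier & O. Sarig, *Measures of maximal entropy for surface diffeomorphisms*, Ann. of Math. **195** (2022), 421–508.

[BCS2] J. Buzzi, S. Crovisier & O. Sarig, *Continuity properties of Lyapunov exponents for surface diffeomorphisms*, Invent. Math. **230** (2022), 767–849.

[BCS3] J. Buzzi, S. Crovisier & O. Sarig, *Strong positive recurrence and exponential mixing for diffeomorphisms*, arXiv:2501.07455.

[DU] M. Denker & M. Urbański, *Ergodic theory of equilibrium states for rational maps*, Nonlinearity **4** (1991), 103–134.

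[dT] H. de Thélin, *Sur les automorphismes réguliers de $\mathbf C^k$*, Publ. Mat. **54** (2010).

[dTDK] H. de Thélin, T.-C. Dinh & L. Kaufmann, *Quantitative dynamics of complex Hénon maps*, arXiv:2609.36105.

[Di] T.-C. Dinh, *Decay of correlations for Hénon maps*, Acta Math. **195** (2005), 253–264.

[Du] R. Dujardin, *A closing lemma for polynomial automorphisms of $\mathbf C^2$*, arXiv:1709.01378.

[FM] S. Friedland & J. Milnor, *Dynamical properties of plane polynomial automorphisms*, Ergodic Theory Dynam. Systems **9** (1989), 67–99.

[He] P. Berger, E. Bedford, F. Bianchi et al., *Hénon maps: a list of open problems*, arXiv:2312.03907.

[IR] I. Inoquio-Renteria & J. Rivera-Letelier, *A characterization of hyperbolic potentials of rational maps*, Bull. Braz. Math. Soc. **43** (2012), 99–127.

[Kad] S. Kadyrov, *Effective uniqueness of Parry measure and exceptional sets in ergodic theory*, Monatsh. Math. **178** (2015).

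[Kat] A. Katok, *Lyapunov exponents, entropy and periodic orbits for diffeomorphisms*, Publ. Math. IHÉS **51** (1980), 137–173.

[LY] F. Ledrappier & L.-S. Young, *The metric entropy of diffeomorphisms. II*, Ann. of Math. **122** (1985), 540–574.

[LuY] C. Luo & D. Yang, *Strong positive recurrence for potential and exponential mixing of equilibrium states of surface diffeomorphisms*, arXiv:2602.04275.

[LZ] M. Luo & Q. Zhou, *Equidistribution of saddle periodic points for automorphisms on compact Kähler manifolds*, arXiv:2609.30204.

[Ly] M. Lyubich, *Entropy properties of rational endomorphisms of the Riemann sphere*, Ergodic Theory Dynam. Systems **3** (1983), 351–385.

[MS] N. Makarov & S. Smirnov, *On "thermodynamics" of rational maps I. Negative spectrum*, Comm. Math. Phys. **211** (2000), 705–743.

[Ma] R. Mañé, *On the uniqueness of the maximizing measure for rational maps*, Bol. Soc. Brasil. Mat. **14** (1983), 27–43.

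[Pa] R. Palais, *Extending diffeomorphisms*, Proc. Amer. Math. Soc. **11** (1960), 274–277.

[Pr] F. Przytycki, *On the Perron–Frobenius–Ruelle operator for rational maps on the Riemann sphere and for Hölder continuous functions*, Bol. Soc. Brasil. Mat. **20** (1990), 95–125.

[PR] F. Przytycki & J. Rivera-Letelier, *Nice inducing schemes and the thermodynamics of rational maps*, Comm. Math. Phys. **301** (2011), 661–707.

[RS] R. Rühr & O. Sarig, *Effective intrinsic ergodicity for countable state Markov shifts*, Israel J. Math. **251** (2022).

[ST] S. Senti & H. Takahasi, *Equilibrium measures for the Hénon map at the first bifurcation*, Nonlinearity **26** (2013).

[UZ] M. Urbański & A. Zdunik, *Equilibrium measures for holomorphic endomorphisms of complex projective spaces*, Fund. Math. **220** (2013).

[Yo] Y. Yomdin, *Volume growth and entropy*, Israel J. Math. **57** (1987), 285–300.
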